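\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}

\begin{document}
\begin{center}\Large\bf Periodicity of steady flows of least action:\\
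Ma\~n\'e's conjecture on surfaces in the smooth topology\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A steady flow of least action without sources or sinks is a Mather measure. Ma\~n\'e conjectured that, for a generic smooth potential, this measure is carried by a single periodic orbit or equilibrium. We prove the conjecture on every closed surface, in the $C^\infty$ topology and in the $C^k$ topology for every $k\ge2$. The case $k=2$ is a theorem of Contreras. In any dimension, we show that the conjecture is equivalent to the density statement in which arbitrary perturbations of the Lagrangian are allowed. The main tool is an iteration of Nash type, in which oscillating potentials reproduce a velocity-dependent perturbation exactly along a Lipschitz graph.
\end{abstract}

\section{Introduction}
\subsection{The stationary action principle}
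Let $M$ be a closed connected Riemannian manifold of dimension $d$. Let $L:TM\to\R$ be a {\it Tonelli Lagrangian}: $L$ is smooth and superlinear in the velocity, and $L_{vv}$ is positive definite. Fix finitely many points $x_i$, with fluxes $\lambda_i$ of sum zero. A {\it steady flow} is a Borel probability measure $\nu$ on $TM$, of finite first moment, such that
\begin{equation}\label{flux}
\int_{TM}d\phi(v)\,d\nu=-\sum_i\lambda_i\phi(x_i)\qquad\text{for all }\phi\in C^1(M).
\end{equation}
The stationary action principle selects the steady flows which minimize $\int L\,d\nu$.

Wolansky [W1] solved this problem for $L=\frac12|v|^2-V(x)$ on Euclidean space. His minimizer consists of geodesic arcs from the sources to the sinks. Any mass that the transport does not use rests at a maximum point of $V$.

For a general Lagrangian, for instance one with a magnetic term, the unused mass circulates. It solves the problem with all $\lambda_i=0$, whose solutions are the {\it minimizing measures} of Mather [Mt, Mn1]. See [BB, W2] for their relation to mass transport. These measures can be as complicated as the invariant measures of any vector field $Y$, as the example $L=\frac12|v-Y(x)|^2$ shows. The question is whether a picture as simple as that of [W1] holds for typical potentials.

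\subsection{Ma\~n\'e's conjecture}
Throughout the paper, equilibria count as periodic orbits. Ma\~n\'e [Mn2] conjectured that for every $L$, and all $V$ in a residual subset of $C^\infty(M)$, the Lagrangian $L-V$ has a unique minimizing measure, supported on a periodic orbit. The same question is asked in $C^k(M)$ for $k\ge2$.

Contreras and Iturriaga [CI] showed that a minimizing periodic orbit can be made hyperbolic and stable under perturbation. The difficulty is therefore to produce one such orbit. Figalli and Rifford [FR] did so with potentials that are small in $C^1$, and with potentials small in $C^2$ when a sufficiently regular critical subsolution exists. Contreras, Figalli and Rifford [CFR] proved that Aubry sets on surfaces are $C^2$-generically hyperbolic. Building on this, Contreras [C] proved the conjecture on surfaces in the $C^2$ topology.

In the $C^\infty$ topology, Massart [Ms2] proved a weaker statement on surfaces, in which a closed one-form may be added to $L$ as well as a potential. In [Ms1] he remarked that the analogy with the closing lemma suggests that the conjecture itself fails for $k>2$. He also gave an example on the two-torus in which no periodic orbit of $L$ can be made minimizing by a $C^4$-small potential. To our knowledge, the conjecture was not known for any $k\ge3$ on the torus or on the surfaces of higher genus.

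\subsection{Main results}
For $2\le k\le\infty$, let $\cO^k(L)$ be the set of $V\in C^k(M)$ for which the Ma\~n\'e set of $L-V$ is a single hyperbolic periodic orbit. For a nonconstant orbit, hyperbolicity is understood within the energy level. The Ma\~n\'e set, recalled in section~\ref{dual}, contains the Aubry set and the supports of all minimizing measures. So for $V\in\cO^k(L)$ there is only one minimizing measure $\nu_V$, and it is periodic.

\begin{theorem}\label{thm1}
Let $L$ be a Tonelli Lagrangian on a closed surface, orientable or not. Then $\cO^k(L)$ is open and dense in $C^k(M)$ for every $2\le k\le\infty$.
\end{theorem}

The main step holds in all dimensions. Give the set of Tonelli Lagrangians the topology of $C^\infty$ convergence on compact subsets of $TM$. Let $\cP$ be the set of those which have at least one minimizing measure supported on a periodic orbit.

\begin{theorem}\label{thm2}
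Let $M$ have any dimension. If $\cP$ is dense in a neighborhood of $L$, then $\cO^\infty(L)$ contains potentials arbitrarily close to $0$ in $C^\infty(M)$. Consequently, the following are equivalent:
\begin{description}
\item{(a)} $\cP$ is dense among the Tonelli Lagrangians on $M$;
\item{(b)} $\cO^k(L)$ is open and dense in $C^k(M)$ for every $L$ and every $2\le k\le\infty$.
\end{description}
\end{theorem}

Thus the restriction to potentials can be removed from Ma\~n\'e's problem. It was known that potentials suffice to perturb finite jets of the return map of one closed orbit, see [CM]. Here we must control the dynamics along an entire graph, which is only Lipschitz.

For the problem with sources and sinks we obtain the following counterpart of [W1].

\begin{corollary}
Let $M$ be a surface and let $V$ belong to the open dense set $\cO^\infty(L)$. For any points and fluxes, every steady flow of least action for $L-V$ is the sum of a superposition of arcs from sources to sinks and a multiple $\beta\nu_V$, $0\le\beta\le1$, of the periodic measure $\nu_V$.
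\end{corollary}

\subsection{Outline}
Section~\ref{dual} recalls what we need from weak KAM theory. In section~\ref{forms} we prove (a) on surfaces, by adding one-forms which are closed near the Mather set. These are magnetic perturbations in general.

Section~\ref{main} replaces general perturbations by potentials. On average, a fast wave $A(x)\cos N\theta(x)$ changes the Hamiltonian $H$ by
\begin{equation}\label{pond}
\frac{A^2\,H_{pp}(d\theta,d\theta)}{4\,(d\theta(H_p))^2},
\end{equation}
and this term depends on the velocity. It is Kapitza's effective potential [LL, \S30]. We use such terms as Nash [N] used primitive metrics, keeping the error inside the cone which they generate. The smoothing at each stage is as in [CDS], and the iterative choice of amplitudes is K\"all\'en's device [K]. The new point is to take $d\theta(H_p)$ very small. Then (\ref{pond}) varies on a short scale in the velocity. This lets us follow a Lipschitz graph with a potential that is small in any prescribed $C^k$ norm. The theorems are proved at the end of that section.

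\section{Dual formulation}\label{dual}
\subsection{Notations}
All bundle projections onto $M$ are denoted by $\pi$. The Legendre transform $L\mapsto H$ is a homeomorphism for the topology above, and it sends $L-V$ to $H+V$. A measure satisfying (\ref{flux}) with zero fluxes is {\it closed}. The {\it critical value} is
$$c(L)=c(H)=-\min\Big\{\int L\,d\nu\ ;\ \nu\text{ a closed probability measure}\Big\}.$$
The {\it Mather set} $\cM(L)$ is the closure of the union of the supports of the minimizers.

The {\it critical action} of a curve is $\int(L+c(L))\,dt$. A curve $\R\to M$ is {\it semi-static} if each compact piece minimizes the critical action among all curves, of any duration, with the same ends. The velocity vectors of these curves form the {\it Ma\~n\'e set} $\cN(L)$. A {\it critical subsolution} is a function $u\in C^1(M)$ with $H(x,du)\le c(H)$.

A compact subset $\Gamma$ of $T^*M$, or of the unit tangent bundle $SM$, is a {\it $\Lambda$-graph} if $\dist(z,z')\le\Lambda\dist(\pi z,\pi z')$ for $z,z'\in\Gamma$. We use the Sasaki metrics, and write $\Gamma(r)$ for the open $r$-neighborhood of $\Gamma$.

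\subsection{Subsolutions and minimizing orbits}
We use the following known facts.
\begin{description}
\item{(F1)} [Mt, Mn2, FS, F]. The number $c(H)$ is the least $c$ for which $H(x,du)\le c$ has a $C^1$ solution. Closed curves have nonnegative critical action, and $L\in\cP$ if and only if one of them has critical action zero. The Mather set is a nonempty compact invariant subset of $\cN(L)$, and every invariant probability measure on it is minimizing. Its Legendre image lies in $\{H=c(H)\}$ and in the graph of $du$, for every critical subsolution $u$. In particular, $\pi$ is injective on $\cM(L)$.

\item{(F2)} The map $L\mapsto c(L)$ is continuous and $L\mapsto\cN(L)$ is upper semicontinuous. (Semi-static curves are orbits of energy $c(L)$, and their defining inequality passes to the limit.)

\item{(F3)} [B]. Every $H$ has an open neighborhood and a constant $\Lambda$ such that each Tonelli Hamiltonian in this neighborhood has a critical subsolution $u$ for which the graph of $du$ is a $\Lambda$-graph.

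The uniformity is contained in the proof of [B, Theorem A]. The subsolution there is $T_s\breve T_1u_0$, where $T,\breve T$ are the Lax--Oleinik semigroups. The time $s$ and the $C^{1,1}$ bound depend only on semiconcavity bounds for fixed-time minimal actions, and on $C^1$ bounds for the flow on a compact set. These bounds are uniform near $H$ once the Hamiltonians are made to agree outside a large compact set. That modification does not change their critical subsolutions.

\item{(F4)} [CI]; see also [C, \S1] and [Ms1, \S2]. Let $k\ge2$, and let a Tonelli Lagrangian of class $C^{k+3}$ have a minimizing measure on a periodic orbit $\gamma$. Add to it a positive multiple of a $C^{k+2}$ function which equals $\dist(\cdot,\pi\gamma)^2$ near $\pi\gamma$ and is positive off $\pi\gamma$. Then $\gamma$ becomes hyperbolic and is the whole Ma\~n\'e set. The property that the Ma\~n\'e set is one hyperbolic periodic orbit persists under $C^2$-small potentials.

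\item{(F5)} [CMP, Proposition 2.1], [Ms2, Proposition 2.5]. On a closed surface, a minimizing measure whose homology class is a real multiple of an integer class is supported on periodic orbits.
\end{description}

\begin{lemma}\label{isolate}
Let $Z$ be a minimal compact invariant subset of $\cM(L)$, and let $U\ge0$ be smooth with zero set $\pi Z$. Then $c(L+U)=c(L)$ and $\cM(L+U)=\cN(L+U)=Z$.
\end{lemma}
\begin{proof}
Let $u$ be a critical subsolution for $L$. By (F1) and strict convexity, $\tilde L=L+U+c(L)-du$ is nonnegative and vanishes exactly on $Z$. This gives the critical value and the Mather set. The infimum of $\int\tilde L\,dt$ over the curves joining two points is continuous in these points. It vanishes on $\pi Z\times\pi Z$, since every forward orbit in $Z$ is dense in $Z$. Hence a semi-static orbit of $L+U$ has $\int_\R\tilde L\,dt<\infty$, and so accumulates on $Z$ in both time directions. It follows that this integral is zero, and the orbit lies in $Z$.
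\end{proof}

\section{Closing by one-forms}\label{forms}
In this section $d=2$. Let $L\notin\cP$. By Lemma~\ref{isolate}, after an arbitrarily small perturbation we may assume that $\cM(L)=\cN(L)=Z$ is a minimal set which is not a periodic orbit. Put $X=\pi Z$. The velocities in $Z$ do not vanish, for otherwise a constant curve would have critical action zero.

We shall choose smooth one-forms $\eta_1,\dots,\eta_b$ and set
$$L_s=L-\sum_js_j\eta_j,\qquad c(s)=c(L_s),\qquad s\in\R^b.$$
The function $c$ is a maximum of affine functions, and its subdifferential is
\begin{equation}\label{subd}
\partial c(s)=\Big\{\Big(\int\eta_j\,d\nu\Big)_{j\le b}\ ;\ \nu\text{ minimizing for }L_s\Big\}.
\end{equation}
Our aim is to refute, for every small $s_0>0$, the assumption
\begin{equation}\label{none}
L_s\notin\cP\qquad\text{for all }|s|\le s_0.
\end{equation}

\subsection{Minimal sets with interior}
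This case uses a standard argument on the flats of Mather's $\alpha$-function; compare [Ms2, \S2].

\begin{lemma}\label{torus}
If $X$ has an interior point and the $\eta_j$ are closed forms giving a basis of $H^1(M,\Z)$, then (\ref{none}) is false.
\end{lemma}
\begin{proof}
By invariance of domain, the flow on $X$ preserves the interior of $X$. Minimality gives $X=M$. So $M$ has Euler characteristic zero and $b\in\{1,2\}$.

Assume (\ref{none}). By (F5), the set $\bigcup_{|s|\le s_0}\partial c(s)$ misses every line spanned by an integer vector. This set is connected, because $\partial c$ is upper semicontinuous with compact convex values. Hence $b=2$ and the set lies in one ray $\R_+h$. Take a small $s\ne0$ orthogonal to $h$. Then $c(s)=c(0)$, and a minimizing measure of $L$ also minimizes for $L_s$. Its support is $Z$. If $u_0,u_s$ are critical subsolutions for $L,L_s$, then (F1) gives $\sum s_j\eta_j=du_0-du_s$ on $X=M$. This is impossible for $s\neq0$.
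\end{proof}

\subsection{Minimal sets without interior}
Suppose now that $X$ has empty interior. Take a chart $(t,y)$ centered at a point of $X$, in which the velocities of $Z$ have $\dot t>0$. The set $X\cap\{t=0\}$ contains no interval, since the orbits through an interval would cover an open set. Let $\Sigma$ be a compact arc of $\{t=0\}$ which meets $X$ and whose ends are not in $X$. We parametrize it by $y$ and denote its length by $|\Sigma|$. Put $K_s=\pi\cM(L_s)\cap\Sigma$.

\begin{lemma}\label{box}
There are one-forms $\eta_1,\dots,\eta_b$, an open set $O\supset X$, numbers $0<T_1<T_2$, and two families $(I_j)$, $(J_j)$, each consisting of $b$ disjoint closed subintervals of $\Sigma$, such that the following holds for small $|s|$.
\begin{description}
\item{i)} The projected orbits of $\cM(L_s)$ stay in a fixed compact subset of $O$. They all cross $\Sigma$, with $\dot t>0$ and with return times in $[T_1,T_2]$.
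\item{ii)} $K_s\subset\bigcup I_j$, and the first return map $R_s$ sends $K_s\cap I_j$ monotonically onto $K_s\cap J_j$.
\item{iii)} Each $\eta_j$ has an integer integral over every closed curve in $O$. Along the orbits in i), its integral counts the crossings of $I_j$.
\end{description}
\end{lemma}
\begin{proof}
By minimality, every orbit in $X$ crosses $\Sigma$ with bounded return times, and $R_0$ is a homeomorphism of the totally disconnected compact set $K_0$. The orbit from $y\in K_0$ to $R_0y$ is an embedded arc. Surround it by a thin rectangle which meets $\Sigma$ only in its two ends. Disjoint arcs crossing this rectangle from end to end preserve their order.

By compactness, we can cut $K_0$ at finitely many gaps into pieces, so that the arcs starting in one piece all cross the interior of one such rectangle. The image of a piece is open and closed in $K_0$. After finitely many further cuts, the images therefore have disjoint convex hulls too. Let $I_j$ and $J_j$ be slight enlargements of the convex hulls of the pieces and of their images.

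Choose functions $0\le\chi_j(y)\le1$ with disjoint supports in the interior of $\Sigma$, such that $\chi_j=1$ on $I_j$ and the closure $Y_j$ of $\{0<\chi_j<1\}$ misses $K_0$. Put $\eta_j=\chi_j(y)\beta(t)\,dt$, where $\beta$ has integral $1$ and support in $(-t_0,t_0)$. Let $O$ be the complement of $\bigcup_j[-t_0,t_0]\times Y_j$. For small $t_0$ it contains $X$, and on $O$ each $\eta_j$ is the differential of a function with values in $\R/\Z$.

By (F2), $\cM(L_s)$ lies in an arbitrarily small neighborhood of $Z$ when $s$ is small. Its projected orbits then cross the same rectangles, and by (F1) they do not meet each other. This proves i)--iii).
\end{proof}

From now on $s_0$ is so small that Lemma~\ref{box} applies for $|s|\le s_0$. For a closed curve $\gamma$ in $O$, write $T(\gamma)$ for its period and $n(\gamma)=(\oint_\gamma\eta_j)_j\in\Z^b$. For a positive integer $P$ let
$$\cC_P=\Big\{\gamma\text{ closed, piecewise $C^1$, in }O\ ;\ T_1\le T(\gamma)\le PT_2,\ \ \sum_jn_j(\gamma)\le P\Big\}.$$

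\begin{lemma}\label{close}
If $y\in K_s$, $1\le r\le P$ and $\Delta=|R_s^ry-y|$ is small enough, then some curve in $\cC_P$ has critical $L_s$-action at most $C\Delta^2$. The constants do not depend on $s,y,r,P$.
\end{lemma}
\begin{proof}
Let $\xi$ be the orbit with $\xi(0)=y$ and $\xi(T)=R_s^ry$. Fix a small $\sigma>0$. Add a linear correction on $[T-\sigma,T]$, in the chart, to turn $\xi|_{[0,T]}$ into a closed curve $\xi^-$. Its integral of $\sum\eta_j$ is an integer within $O(\Delta)$ of $r$, so $\xi^-\in\cC_P$. In the same way, turn $\xi|_{[T,T+\sigma]}$ into a curve $\xi^+$ from $y$ to $\xi(T+\sigma)$. The first variations of the two corrections cancel. So the critical actions satisfy
$$A(\xi^-)+A(\xi^+)\le A(\xi|_{[0,T+\sigma]})+C\Delta^2.$$
Since $\xi$ is semi-static, $A(\xi^+)\ge A(\xi|_{[0,T+\sigma]})$.
\end{proof}

The next lemma says that nearly integer fluxes force a close return.

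\begin{lemma}\label{iet}
Assume (\ref{none}). Let $h\in\partial c(s)$, $T\ge T_1$ and $n\in\Z^b$, with $p:=\sum n_j\le P$ and
$$\delta:=\sum_j|Th_j-n_j|<\min\Big\{\frac{T_1}{T_2},\frac1{100P}\Big\}.$$
Then $|R_s^ry-y|\le8|\Sigma|\delta$ for some $y\in K_s$ and $1\le r\le P$.
\end{lemma}
\begin{proof}
By (\ref{subd}), $h$ comes from a minimizing measure. Its flux through $\Sigma$ is an $R_s$-invariant measure $\varpi$ on $K_s$, with $\varpi(I_j)=h_j$ and total mass at least $1/T_2$. It has no atoms, by (\ref{none}). Put $l=Th$. The assumptions give $n_j\ge0$ and $p\ge1$.

For a vector $w$ with nonnegative entries, define an interval exchange $S_w$ as follows. Cut $[0,\sum w_j]$ into intervals of lengths $w_j$, in the order of the $I_j$. Rearrange them in the order of the $J_j$, and reverse those for which $R_s$ is decreasing. Let $Y:(0,\sum l_j)\to K_s$ be the nondecreasing map which pushes Lebesgue measure to $T\varpi$. By Lemma~\ref{box}, $R_s\circ Y=Y\circ S_l$ almost everywhere.

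The cut points of $S_l$ and $S_n$ differ by at most $\delta$, and their corresponding branches differ by at most $2\delta$. The map $S_n$ permutes the $p$ unit intervals of $[0,p]$ isometrically. Let $\mathcal E$ be the union of their middle halves. By induction on $i\le p$, a point $z\in\mathcal E$ follows the same branches under both maps, and $|S_l^iz-S_n^iz|\le2i\delta$.

Let $r(z)\le p$ be the period of the unit interval containing $z$. If $S_n^{r}$ reversed this interval, then $S_l^{r}$ would be a reflection on its middle half, with a fixed point near the center. Then $S_l^{2r}$ would be the identity on an interval, and $R_s$ would have a periodic point, contrary to (\ref{none}). So $S_n^{r(z)}z=z$, and $|S_l^{r(z)}z-z|\le2p\delta$ on $\mathcal E$. Extending $Y$ monotonically to $\R$ with values in $\Sigma$, we get
$$\int_{\mathcal E}\big|Y(S_l^{r(z)}z)-Y(z)\big|\,dz\le\int_\R\big(Y(z+2p\delta)-Y(z-2p\delta)\big)\,dz\le4p\delta|\Sigma|.$$
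Since $\mathcal E$ has measure $p/2$, the lemma follows.
\end{proof}

\begin{proposition}\label{dense}
On a closed surface, $\cP$ is dense among the Tonelli Lagrangians.
\end{proposition}
\begin{proof}
By Lemma~\ref{torus}, it remains to refute (\ref{none}) for the forms of Lemma~\ref{box}. Assume it, and define for $|s|\le s_0$
$$f(s)=\inf_{\gamma\in\cC_P}\Big[\int_\gamma L\,dt-s\cdot n(\gamma)+T(\gamma)c(s)\Big].$$
The periods lie in a compact subset of $(0,\infty)$. So Tonelli's existence theorem, (F1) and (\ref{none}) give $f>0$. By superlinearity, nearly optimal curves have bounded length. Hence $f(s)$ is the minimum of $A-s\cdot n+Tc(s)$ over a fixed compact set of triples $(A,n,T)\in\R\times\Z^b\times[T_1,PT_2]$ with $\sum n_j\le P$. In particular, $f$ is continuous.

Among $P+1$ successive crossings of $\Sigma$, two are within $|\Sigma|/P$ of each other. Lemma~\ref{close} therefore gives $f(0)\le C/P^2$ for large $P$. Fix a small $\kappa>0$. In the spirit of Ekeland's principle [E], let $s$ minimize $\sqrt{f(s)}+\kappa|s|$. Then $\sqrt{f(s)}+\kappa|s|\le C/P$, so $|s|<s_0$ when $P$ is large. If $(A,n,T)$ realizes $f(s)$, then for $s'$ near $s$
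$$A-s'\cdot n+Tc(s')\ge f(s')\ge f(s)-2\kappa\sqrt{f(s)}\,|s'-s|,$$
with equality at $s'=s$. The left side is convex in $s'$, so some $h\in\partial c(s)$ satisfies
$$|Th-n|\le2\kappa\sqrt{f(s)}\le C\kappa/P.$$
For small $\kappa$, Lemmas~\ref{iet} and~\ref{close} apply and give $f(s)\le C\kappa^2f(s)$. Here $C$ depends neither on $\kappa$ nor on $P$. This contradicts $f(s)>0$.
\end{proof}

\section{Proof of the main results}\label{main}
\subsection{Energy levels and jets}
Let $d\ge2$, and let $H$ be a Tonelli Hamiltonian with $\min_pH(x,p)<0$ for all $x$. Fix $e_0\in(0,1)$ with $\min_pH(x,p)<-3e_0$ for all $x$. By strict convexity,
$$(x,p)\mapsto(x,\omega,e)=\big(x,\,H_p/|H_p|,\,H\big)$$
identifies $\cD=\{|H|\le3e_0\}$ with $SM\times[-3e_0,3e_0]$. Let $\pr:\cD\to SM$ be the projection. A small function $F$ on $SM$ defines the hypersurface
$$\cS_F=\{e=-F(x,\omega)\}.$$
When $F=V(x)$, this is the zero level of $H+V$. We shall move $\cS_F$ by Hamiltonian diffeomorphisms until $F$ agrees with a potential along a given graph.

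Fix an integer $k\ge2$, and put
$$n=40k,\qquad m=2n+1.$$
On the polynomials of degree at most $n$ in $z\in\R^{d-1}$, fix an $O(d-1)$-invariant norm. Let $J_\xi$ be the Taylor polynomial of degree $n$ of $(1+\xi\cdot z)^{-2}$, and put
$$q=\int_{1<|\xi|<2}J_\xi\,d\xi.$$
The polynomial $q$ is $O(d-1)$-invariant.

\begin{lemma}\label{cone}
There are nonzero vectors $\xi_1,\dots,\xi_I$, a number $\eta>0$, and smooth positive functions $w_i(Y;J_1,\dots,J_I)$, defined near the set where $\|Y-q\|\le2\eta$ and all $\|J_i-J_{\xi_i}\|\le2\eta$, such that $\sum_iw_iJ_i=Y$.
\end{lemma}
\begin{proof}
Suppose a linear functional is nonnegative on all $J_\xi$ with $1<|\xi|<2$, and nonpositive on $q$. Then it vanishes on these $J_\xi=\sum_{l\le n}(l+1)(-\xi\cdot z)^l$. Separating degrees in $\xi$, it vanishes on all powers $(\xi\cdot z)^l$, $l\le n$, so it is zero. Thus $q$ is interior to the convex cone generated by the $J_\xi$, and hence to the cone generated by finitely many $J_{\xi_i}$. These span the space, and $q$ is a combination of them with strictly positive coefficients. Apply the implicit function theorem.
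\end{proof}

For a function $G$ on $SM$ and $\rho>0$, let $j_\rho G(x,\omega)$ be the Taylor polynomial of degree $n$ at $0$ of
$$z\mapsto G\Big(x,\frac{\omega+\rho z}{|\omega+\rho z|}\Big),\qquad z\in\omega^\perp\cong\R^{d-1}.$$
Its distance to a multiple of $q$ does not depend on the isometry chosen. Derivatives on $SM$ are measured in a fixed finite atlas of bundle charts.

To a small parameter $\tau$ we associate
$$\eps=\tau^{n+1/2},\qquad\lambda=\tau^{-12}.$$
Given a constant $C_0$, we call $G$ {\it $(\tau,\rho)$-admissible} on a set if, on that set,
\begin{equation}\label{adm}
|\partial_x^a\partial_\omega^bG|\le C_0\,\eps\lambda^a\rho^{-b}\quad(a+b\le m),\qquad\big\|\eps^{-1}j_\rho G-q\big\|\le\eta.
\end{equation}
The parameters of the next stage will be
$$\tau'=\tau^{5/4},\qquad\rho'=\tau^{1/4}\rho,\qquad\eps'=\eps^{5/4},\qquad\lambda'=\tau^{-15}.$$

\subsection{The inductive step}
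\begin{lemma}\label{step}
There are $\rho_0\in(0,1)$ and $C_*$, depending only on $H$ and $k$, with the following property. Fix $C_0\ge C_*+1$ and $\Lambda$. Let $\tau$ be small enough in terms of $H,k,C_0,\Lambda$, and let $\tau\le\rho\le\rho_0$. Let $\Gamma\subset SM$ be a $\Lambda$-graph. Suppose that $V\in C^\infty(M)$ and $F\in C^\infty(SM)$ satisfy
\begin{equation}\label{hyp}
\|V\|_{C^1},\ \|F\|_{C^1}\le e_0,\qquad|\partial^aV|\le\lambda^{a-1}\quad(2\le a\le m),
\end{equation}
and that $G=F-V$ is $(\tau,\rho)$-admissible on $\cU=\Gamma(\tau^{3/2})$.

Then there are smooth $V',F'$ and a Hamiltonian diffeomorphism $\Psi$, supported in the interior of $\cD$, such that $\Psi(\cS_F)=\cS_{F'}$ and:
\begin{description}
\item{i)} $\|V'-V\|_{C^k}+\|F'-F\|_{C^1}+\|\Psi-\id\|_{C^1}\le\tau^3$;
\item{ii)} $|\partial^aV'|\le(\lambda')^{a-1}$ for $2\le a\le m$;
\item{iii)} $G'=F'-V'$ is $(\tau',\rho')$-admissible on $\Gamma(2(\tau')^{3/2})$.
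\end{description}
\end{lemma}

\begin{proof}
We use a cell size $\ell$, a smoothing frequency $\mu$ and a wave frequency $N$:
$$\ell=\tau^{7/4},\qquad\mu=\tau^{-13},\qquad N=\tau^{-15}=\lambda'.$$
Note that
$$(\tau')^{3/2}\ll\ell\ll\tau^{3/2}\ll\rho'\ll\rho,\qquad\frac\lambda\mu=\tau,\qquad\frac\mu{N\rho}\le\tau,\qquad\tau^m=\eps^2.$$
Constants depend only on $H,k,C_0,\Lambda$ and on the order of differentiation. We write $f=O_\mu(\delta)$ if
$$|\partial_x^a\partial_p^bf|\le C_{a,b}\,\delta\,\mu^a\rho^{-b}\qquad\text{for all }a,b\ge0.$$
Here $\partial_p$ stands for derivatives along the fibers of $\cD$ or $SM$. The class $O_N(\delta)$ is defined in the same way. Since $\mu\ge1/\rho$, these classes do not depend on the choice of bundle coordinates. Functions on phase space are considered on $\pr^{-1}\cU$.

\medskip\noindent{\bf Step 1: cells and phases.}
Let $\{x_j\}$ be a maximal $\ell$-separated subset of $\pi\Gamma$, with $(x_j,\omega_j)\in\Gamma$. Each ball $B_j=B(x_j,4\ell)$ meets a bounded number of the others. Choose $\chi_j$ supported in $B(x_j,3\ell)$, with $|\partial^a\chi_j|\le C_a\ell^{-a}$ and with $\sum\chi_j^2=1$ within distance $\ell$ of $\pi\Gamma$.

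Near $x_j$ choose an orthonormal frame $E_1,\dots,E_d$ with $E_d(x_j)=\omega_j$, and functions $y^1,\dots,y^d$ whose differentials at $x_j$ are dual to it. We take them with derivatives bounded uniformly in $j$. Write $H_p=\sum v^lE_l$. Then
$$\zeta_j=(v^1,\dots,v^{d-1})/v^d$$
is a fiber coordinate on $SM$ near $E_d$. Since $\Gamma$ is a $\Lambda$-graph,
\begin{equation}\label{narrow}
|\zeta_j|\le C\tau^{3/2}\le\rho'\qquad\text{on the part of $\cU$ over }B_j.
\end{equation}
Conversely, for any fixed $C$, the set $\cU$ contains $\{\dist(x,x_j)<5\ell,\ |\zeta_j|\le C\ell\}$. For a function $f$ on $\cU$, let $\cJ_jf(x)$ be the Taylor polynomial of degree $n$ of $z\mapsto f(x,\zeta_j=\rho z)$. This is $j_\rho f(x,E_d(x))$. The operator $\cJ_j$ preserves the classes $O_\mu(\delta)$.

For $\alpha=(j,i)$ with $1\le i\le I$, define on $B_j$
$$\theta_\alpha=\rho\,y^d+\xi_i\cdot(y^1,\dots,y^{d-1}).$$
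Writing $\dot\theta=d\theta(H_p)$ and $z=\zeta_j/\rho$, we have
\begin{equation}\label{thetadot}
\dot\theta_\alpha=\rho\,v^d\,(1+\xi_i\cdot z+r_\alpha),
\end{equation}
where $r_\alpha$ is affine in $z$, with coefficients bounded by $C\ell/\rho$. By (\ref{narrow}), $\dot\theta_\alpha/\rho$ lies in a fixed interval $[1/C_1,C_1]$, and it is $O_\mu(1)$. Hence
$$g_\alpha:=\frac{\rho^2H_{pp}(d\theta_\alpha,d\theta_\alpha)}{4\dot\theta_\alpha^2}=O_\mu(1).$$

Assign bounded integers $t_\alpha\ge0$ to the indices, so that distinct indices whose balls meet receive distinct integers. Put $\varphi_\alpha=(2C_1^2)^{t_\alpha}N\theta_\alpha$. Then each of the phases $\varphi=\varphi_\alpha$, $\varphi_\alpha+\varphi_\beta$, and $\varphi_\alpha-\varphi_\beta$ with $\alpha\ne\beta$, satisfies on its domain
\begin{equation}\label{nonres}
d\varphi=O_\mu(N),\qquad1/\dot\varphi=O_\mu\big(1/(N\rho)\big).
\end{equation}

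\medskip\noindent{\bf Step 2: smoothing.}
Mollify at scale $1/\mu$, in charts, with a compactly supported kernel whose moments of orders $1,\dots,m$ vanish. From $V$ we obtain $\tilde V$ with
\begin{equation}\label{mollV}
\|V-\tilde V\|_{C^a}\le C\tau^m\mu^a\quad(a\le m),\qquad\|\tilde V\|_{C^a}\le C_a\mu^{a-1}\quad(a\ge1).
\end{equation}
By (\ref{adm}), the derivatives of $\eps^{-1}\cJ_jG$ of order $a\le n+1$ are bounded by $C\lambda^a$. Mollifying this function gives $Y_j=O_\mu(1)$ on $B_j$, with
\begin{equation}\label{mollG}
\|\partial^a(Y_j-\eps^{-1}\cJ_jG)\|\le C\tau^{n+1}\mu^a\quad(a\le n+1),\qquad\|Y_j-q\|\le\tfrac32\eta.
\end{equation}

Put $\tilde H=H+\tilde V$ and $Df=\{f,\tilde H\}$, where $\{f,S\}=f_xS_p-f_pS_x$. Let $f^\flat(x,\omega)=f(x,\omega,-\tilde V(x))$ be the restriction of $f$ to $\{\tilde H=0\}$. By (\ref{mollV}), $f=O_\mu(\delta)$ implies $Df=O_\mu(\mu\delta)$ and $f^\flat=O_\mu(\delta)$.

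The factor $H_{pp}(d\theta_\alpha,d\theta_\alpha)/(v^d)^2$ is bounded below, and has bounded derivatives in $\zeta_j$. So (\ref{thetadot}) gives
\begin{equation}\label{gjet}
\cJ_jg_\alpha^\flat=h_\alpha J_\alpha,\qquad\|J_\alpha-J_{\xi_i}\|\le C_2(\rho+\ell/\rho).
\end{equation}
Here $h_\alpha(x)>0$ is the constant term of the left side, the functions $h_\alpha$, $1/h_\alpha$, $J_\alpha$ are $O_\mu(1)$, and $C_2$ depends only on $H$ and $k$. We fix $\rho_0$ with $C_2\rho_0\le\eta$. Then $\|J_\alpha-J_{\xi_i}\|\le2\eta$ for small $\tau$.

\medskip\noindent{\bf Step 3: averaging.}
Let $\sigma_\alpha(x)=O_\mu(1)$ be real functions on $B_j$, to be chosen in Step 4. Set
$$A_\alpha=\sqrt\eps\,\rho\,\chi_j\sigma_\alpha,\qquad W=\sum_\alpha A_\alpha\cos\varphi_\alpha,\qquad V'=\tilde V+W.$$

For a phase satisfying (\ref{nonres}) and $f=O_\mu(\delta)$, define
$$f_0=\frac f{\ii\dot\varphi},\qquad f_{l+1}=-\frac{Df_l}{\ii\dot\varphi},\qquad\cT_\varphi f=\sum_{l=0}^mf_l.$$
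Then $f_l=O_\mu(\tau^l\delta/(N\rho))$, and
\begin{equation}\label{homol}
D(e^{\ii\varphi}\cT_\varphi f)=e^{\ii\varphi}(f+Df_m),\qquad Df_m=O_\mu(\tau^{m+1}\delta).
\end{equation}
Put $S_1=\sum_\alpha\re(e^{\ii\varphi_\alpha}\cT_{\varphi_\alpha}A_\alpha)$. We have
$$W=O_N(\sqrt\eps\,\rho),\qquad S_1=O_N(\sqrt\eps/N),\qquad DS_1=W+O_N(\eps^2).$$

Since $W$ does not depend on $p$, we have $\{W,S_1\}=dW\cdot\partial_pS_1$. Expanding the product,
\begin{equation}\label{split}
\tfrac12\{W,S_1\}=\Pi+\sum_\varphi\re(e^{\ii\varphi}f_\varphi),\qquad f_\varphi=O_\mu(\eps).
\end{equation}
The sum runs over the phases $\varphi_\alpha+\varphi_\beta$, and $\varphi_\alpha-\varphi_\beta$ with $\alpha\neq\beta$. It has a bounded number of nonzero terms at each point. The nonoscillating part is $\Pi=\eps\sum_\alpha\Pi_\alpha(\chi_j\sigma_\alpha,\chi_j\sigma_\alpha)$, where, for real functions $f,f'$ of $x$,
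$$\Pi_\alpha(f,f')=\frac{\rho^2}4\re\Big[(\ii f\,d\varphi_\alpha+df)\cdot\overline{\partial_p\cT_{\varphi_\alpha}f'}\Big].$$
The leading term of $\partial_p\cT_{\varphi_\alpha}f'$ is $\ii f'H_{pp}\,d\varphi_\alpha/\dot\varphi_\alpha^2$. Therefore
\begin{equation}\label{bilinear}
\Pi_\alpha(f,f')=ff'g_\alpha+\cB_\alpha(f,f'),
\end{equation}
where $\cB_\alpha$ is a bilinear differential operator which sends $O_\mu(\delta)\times O_\mu(\delta')$ into $O_\mu(\tau\delta\delta')$.

Put $S_2=\sum_\varphi\re(e^{\ii\varphi}\cT_\varphi f_\varphi)=O_N(\eps/(N\rho))$ and $S=S_1+S_2$. Multiply $S$ by a cutoff which is compactly supported in $\cU\times(-3e_0,3e_0)$, equals $1$ on $\Gamma(\tau^{3/2}/2)\times[-2e_0,2e_0]$, and has derivatives of order $a$ bounded by $C_a\tau^{-3a/2}$. Let $\Psi$ be the time-one map of the resulting Hamiltonian. Then
\begin{equation}\label{Psi}
\|\Psi-\id\|_{C^0}\le C\sqrt\eps,\qquad\|\Psi-\id\|_{C^1}\le C\sqrt\eps\,N.
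\end{equation}
The cutoff equals $1$ along the trajectories which start in $\Gamma(\tau^{3/2}/4)\times[-e_0,e_0]$, and we now work on this set.

In the variables $(Nx,p/\rho)$, the Hamiltonian vector field of $S$ and each of its derivatives are bounded by $C\sqrt\eps/\rho$. So its flow preserves the classes $O_N(\delta)$, and $\{\cdot,S\}$ gains a factor $\sqrt\eps/\rho$. Likewise $\{\cdot,S_2\}$ gains a factor $\eps/\rho^2$. We also have
$$\{\tilde H,S\}=-W-DS_2+O_N(\eps^2),\qquad DS_2=O_N(\eps).$$
Apply Taylor's formula along the flow, to second order for $\tilde H$ and to first order for $W$:
\begin{align*}
(\tilde H+W)\circ\Psi&=\tilde H+W+\{\tilde H,S\}+\{W,S\}+\tfrac12\{\{\tilde H,S\},S\}+O_N(\eps^{3/2}/\rho)\\
&=\tilde H-DS_2+\tfrac12\{W,S_1\}+O_N(\eps^{3/2}/\rho).
\end{align*}
By (\ref{homol}) and (\ref{split}), this says that
\begin{equation}\label{nf}
(H+V')\circ\Psi=H+\tilde V+\Pi+\mathcal E,\qquad\mathcal E=O_N(\eps^{3/2}/\tau).
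\end{equation}

\medskip\noindent{\bf Step 4: the amplitudes.}
We want $\Pi^\flat$ to remove all of $G$ except for a reserve $\eps'Q'$, which keeps the new error inside the cone. Here
$$Q'=\sum_j\chi_j^2\,q(\zeta_j/\rho').$$
Put $\cB(\sigma)=\sum_\alpha\cB_\alpha(\chi_j\sigma_\alpha,\chi_j\sigma_\alpha)^\flat$ and $q'(z)=(\eps'/\eps)\,q(\tau^{-1/4}z)$. Since $\eps'/\eps=\tau^{n/4+1/8}$ and $q$ has degree at most $n$, we have $\|q'\|\le C\tau^{1/8}$. On $\Gamma(\ell)$, where $\sum\chi_j^2=1$,
\begin{equation}\label{R}
G-\Pi^\flat-\eps'Q'=\eps\sum_j\chi_j^2R_j,\qquad
R_j=\frac G\eps-q'(\zeta_j/\rho)-\sum_i\sigma_{j,i}^2\,g_{j,i}^\flat-\cB(\sigma).
\end{equation}

Define a map $\Theta$ on families $\sigma=(\sigma_\alpha)=O_\mu(1)$ by
$$\Theta(\sigma)_{j,i}=\Big[h_{j,i}^{-1}\,w_i\big(Y_j-q'-\cJ_j\cB(\sigma);\,J_{j,1},\dots,J_{j,I}\big)\Big]^{1/2}.$$
By (\ref{mollG}), (\ref{gjet}) and (\ref{bilinear}), the arguments lie in the domain of Lemma~\ref{cone} when $\tau$ is small. Hence $\Theta(\sigma)=O_\mu(1)$ and
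$$\sum_i\Theta(\sigma)_{j,i}^2\,\cJ_jg_{j,i}^\flat=Y_j-q'-\cJ_j\cB(\sigma).$$
If two such families differ by $O_\mu(\delta)$, their images differ by $O_\mu(\tau\delta)$. We take $\sigma=\Theta^m(0)$. The number of iterations is fixed, so $\sigma=O_\mu(1)$ and $\Theta(\sigma)-\sigma=O_\mu(\tau^m)$. Together with (\ref{mollG}) and (\ref{adm}), this gives, in the coordinates $(x,\zeta_j)$,
\begin{align}
|\partial_x^a\partial_\zeta^bR_j(x,0)|&\le C\tau^{n+1}\mu^a\rho^{-b}&&(a,b\le n,\ x\in B_j),\label{R0}\\
|\partial_x^a\partial_\zeta^bR_j|&\le C\mu^a\rho^{-b}&&(a+b\le m,\text{ on $\cU$ over }B_j).\label{R1}
\end{align}

\medskip\noindent{\bf Step 5: the new error.}
Write $f\prec\delta$ if $|\partial_x^a\partial_\omega^bf|\le C\delta N^a(\rho')^{-b}$ for $a+b\le m$. We claim that, on the part of $\Gamma(\ell)$ over $B_j$,
\begin{equation}\label{Rsmall}
R_j\prec\tau^{(n+1)/4}=\tau^{1/8}\eps'/\eps.
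\end{equation}
For $a+b\ge n+1$ this follows from (\ref{R1}), since $\mu/N$ and $\rho'/\rho$ are at most $\tau^{1/4}$. Let $a+b\le n$. At the points considered, $|\zeta_j|\le C\ell\le\rho'$, and the segment from $0$ to $\zeta_j$ lies in $\cU$. Expand $\partial_x^a\partial_\zeta^bR_j$ in $\zeta$ to order $n-b$. By (\ref{R0}), the polynomial part is at most $C\tau^{n+1}\mu^a\rho^{-b}$. Since $a+n+1\le m$, (\ref{R1}) bounds the remainder by $C\mu^a\rho^{-n-1}(\rho')^{n+1-b}$. This proves (\ref{Rsmall}).

Let $\iota(x,\omega)=(x,\omega,-F(x,\omega))$ and $\psi=\pr\circ\Psi\circ\iota$. By (\ref{hyp}) and (\ref{Psi}), $\psi$ is a diffeomorphism of $SM$, equal to the identity outside $\cU$. Thus $\Psi(\cS_F)=\cS_{F'}$, where $F'\circ\psi=-H\circ\Psi\circ\iota$. The second derivatives of $F=V+G$ on $\cU$ are at most $C\lambda$, so $\|F'-F\|_{C^1}\le C\sqrt\eps\,N$. Moreover $\|W\|_{C^a}\le C_a\sqrt\eps\,N^a$ and $\sqrt\eps\,N^k\le\tau^{5k}$. With (\ref{mollV}) and (\ref{Psi}), these bounds give i) and ii).

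By (\ref{nf}), on $\Gamma(\ell)$ we have
$$G'\circ\psi=-(H+V')\circ\Psi\circ\iota=(G-\Pi^\flat)+(V-\tilde V)+(\Pi^\flat-\Pi\circ\iota)-\mathcal E\circ\iota.$$
Here $V-\tilde V\prec\eps^2$ and $\mathcal E\circ\iota\prec\eps^{3/2}/\tau$. Also $\Pi^\flat-\Pi\circ\iota\prec\eps^2/\rho$, because $\Pi=O_\mu(\eps)$ and $F-\tilde V\prec\eps$. All three bounds are smaller than $\tau^{1/8}\eps'$. So (\ref{R}) and (\ref{Rsmall}) give $G'\circ\psi-\eps'Q'\prec\tau^{1/8}\eps'$.

By (\ref{narrow}) and the bounded overlap of the cells,
\begin{equation}\label{Qbound}
|\partial_x^a\partial_\omega^bQ'|\le C_*N^a(\rho')^{-b}\qquad(a+b\le m+1),
\end{equation}
with $C_*$ independent of $C_0$ and $\Lambda$. In the variables $(Nx,\omega/\rho')$, the $C^m$ norm of $\psi-\id$ on $\Gamma(\ell)$ is at most $C\sqrt\eps/\rho'\le\tau$. We may therefore compose with $\psi^{-1}$, and obtain
\begin{equation}\label{newG}
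G'-\eps'Q'\prec\tau^{1/8}\eps'\qquad\text{on }\Gamma(\ell/2)\supset\Gamma(2(\tau')^{3/2}).
\end{equation}
Since $C_0\ge C_*+1$, (\ref{Qbound}) and (\ref{newG}) give the first condition of admissibility.

For the second, let $(x,\omega)\in\Gamma(\ell)$ with $x\in B_j$. Then $|\omega-E_d(x)|\le C\ell$. The map which sends $w\in\omega^\perp$ to the coordinate $\zeta_j$ of the direction of $\omega+w$ therefore differs from a linear isometry by $O(\ell)$ in $C^n$ near $0$. As $q$ is invariant under isometries and $\sum\chi_j^2=1$, we get $\|j_{\rho'}Q'-q\|\le C\ell/\rho'\le C\tau^{1/2}$. By (\ref{newG}), $\|(\eps')^{-1}j_{\rho'}G'-q\|\le C\tau^{1/8}\le\eta$.
\end{proof}

\subsection{Realization along a Lipschitz graph}
\begin{proposition}\label{realize}
Let $Z_0\subset SM$ be a compact set on which $\pi$ is injective. There are $Q\in C^\infty(SM)$ and a neighborhood $\cW$ of $Z_0$ such that, for all $\Lambda,\delta>0$, the following holds whenever $\eps>0$ and $|c|$ are small enough.

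Let $F\in C^\infty(SM)$ satisfy $\|F+c-\eps Q\|_{C^m}\le\eps^2$. Let $\hat\Gamma\subset\{|H|\le e_0\}$ be a $\Lambda$-graph with $\pr\hat\Gamma\subset\cW$. Then there are $V\in C^k(M)$, $F_\infty\in C^1(SM)$, and a diffeomorphism $\Phi$ which is a $C^1$ limit of Hamiltonian diffeomorphisms supported in $\cD$, such that
$$\|V\|_{C^k}+\|\Phi-\id\|_{C^1}<\delta,\qquad\Phi(\cS_F)=\cS_{F_\infty},$$
and $F_\infty-V$ vanishes, together with its differential, on $\pr\Phi(\hat\Gamma)$.
\end{proposition}
\begin{proof}
Let $\omega_0$ be a smooth unit vector field near $\pi Z_0$ which approximates uniformly the continuous field defined by $Z_0$. Near $Z_0$, let $Q$ take the value $q(\zeta/\rho_0)$ at the direction of $\omega_0(x)+\zeta$, for $\zeta\perp\omega_0(x)$. Extend $Q$ smoothly to $SM$. If the approximation is good enough, then $\|j_{\rho_0}Q-q\|<\eta/2$ on the closure of a neighborhood $\cW$ of $Z_0$. Fix $C_0\ge1+\max\{C_*,\|Q\|_{C^m}\}$. Choose $\Lambda'$ so that $\pr\Phi(\hat\Gamma)$ is a $\Lambda'$-graph whenever $\hat\Gamma$ is as in the statement and $\Phi$ is $C^1$-close to the identity.

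Define $\tau_0$ by $\eps=\tau_0^{n+1/2}$. Put $V_0=-c$, $F_0=F$ and $\Phi_0=\id$. For small $\eps$ and $|c|$, the hypotheses of Lemma~\ref{step} hold with the parameters $(\tau_0,\rho_0)$, the constant $\Lambda'$ and the graph $\Gamma_0=\pr\hat\Gamma$. Apply the lemma repeatedly, setting
$$\tau_{r+1}=\tau_r^{5/4},\qquad\rho_{r+1}=\tau_r^{1/4}\rho_r,\qquad\Phi_{r+1}=\Psi_r\circ\Phi_r,\qquad\Gamma_r=\pr\Phi_r(\hat\Gamma).$$
The sum $\sum\tau_r^3$ is as small as we wish. So by i), the $C^1$ bounds in (\ref{hyp}) persist, and every $\Gamma_r$ is a $\Lambda'$-graph. The set $\Gamma_{r+1}$ lies within $C\tau_r^3$ of $\Gamma_r$. Hence ii) and iii) supply the remaining hypotheses for the next stage.

By i), $V_r\to V$ in $C^k$, while $F_r\to F_\infty$ and $\Phi_r\to\Phi$ in $C^1$. By (\ref{adm}), the function $F_r-V_r$ and its differential are bounded on $\Gamma_r$ by $C\tau_r^{n-12}$. Let $r\to\infty$.
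\end{proof}

\subsection{Completion of the proofs}
\noindent{\bf Proof of Theorem~\ref{thm2}.}
Assume that $\cP$ is dense in a neighborhood of $L$. It suffices to find, for each $k\ge2$, an arbitrarily small $V\in C^k(M)$ such that $L-V$ has a periodic minimizing measure. Indeed, apply this with $k+3$ in place of $k$, use (F4), and approximate the resulting potential in $C^k$ by a smooth one.

We may assume that $L\notin\cP$, which forces $d\ge2$. Choose $Z$ and a small $U$ as in Lemma~\ref{isolate}. Replace $L$ by $L+U$, and add a constant so that $c(L)=0$. Constant curves have positive action, so $\min_pH(x,p)=-L(x,0)<0$. Let $Z^*\subset\{H=0\}$ be the Legendre image of $Z$. Take $Q$ and $\cW$ from Proposition~\ref{realize} for $Z_0=\pr Z^*$, and take $\Lambda$ from (F3).

We first construct subsolutions with a uniform margin away from $Z$. Choose $r_0>0$ and an open set $\Omega\supset\pi Z$ with the following property: if a $\Lambda$-graph passes within $r_0$ of every point of $Z^*$, then its part over $\overline\Omega$ lies in $\{|H|\le e_0\}\cap\pr^{-1}\cW$. Choose a smooth function $0\le U_1\le U/2$ which vanishes near $\pi Z$ and satisfies $U_1\ge\kappa>0$ outside $\Omega$. We take it so small that $H+U_1$ lies in the neighborhood given by (F3).

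By Lemma~\ref{isolate}, $\cN(L-U_1)=Z$. So by (F2), for $K$ near $H$, the minimizing measures of $K+U_1$ lie over $\{U_1=0\}$. This implies $c(K+U_1)=c(K)$. By (F3), there is a function $u$ such that the graph of $du$ is a $\Lambda$-graph and
\begin{equation}\label{margin}
K(x,du)\le c(K)-U_1(x).
\end{equation}
As $K\to H$, these functions are precompact in $C^1$ up to constants, and their limits are critical subsolutions of $H$. By (F1), the graph of $du$ passes within $r_0$ of every point of $Z^*$ once $K$ is close to $H$. Its part $\hat\Gamma$ over $\overline\Omega$ then satisfies the assumptions of Proposition~\ref{realize}.

Next we choose $K$. Let $\chi$ be a cutoff supported in $(-3e_0,3e_0)$ and equal to $1$ on $[-2e_0,2e_0]$. For small $\eps$, the Hamiltonian $K_\eps=H+\eps\chi(H)Q$ is Tonelli and close to $H$. By hypothesis, there is a Tonelli Hamiltonian $K$, as close to $K_\eps$ as we wish, with a minimizing measure on a periodic orbit $\gamma$. Put $c=c(K)$, which tends to $0$ with $\eps$. The level $\{K_\eps=c\}$ is $\cS_{\eps Q-c}$. So we can arrange that
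$$\{K=c\}=\cS_F,\qquad\|F+c-\eps Q\|_{C^m}\le\eps^2.$$
This level is regular, so $\gamma$ is not constant. By (F1) and (\ref{margin}), $\gamma\subset\hat\Gamma\cap\cS_F$.

Fix $\delta$ small in terms of $\kappa$ and $\Lambda$, and then $\eps$ small. Let $V,F_\infty,\Phi$ be given by Proposition~\ref{realize}. Since $\Phi$ is $C^1$-close to the identity, it maps the graph of $du$ to the graph of a Lipschitz one-form. Since $\Phi$ preserves $\oint p\,dx$, this form is exact. Call it $dw$. We claim that
\begin{equation}\label{subsol}
H(x,dw)+V(x)\le0\qquad\text{on }M.
\end{equation}
Let $z$ be a point of the graph of $du$. If $\pi z\notin\Omega$, then $K(z)-c\le-\kappa$. Hence $(H+V)(\Phi z)<0$, as $\delta$ and $\eps$ are small. If $\pi z\in\Omega$, then $z\in\hat\Gamma$, and $z$ lies on or below $\cS_F$ in the coordinate $e$. So $\Phi z$ lies on or below $\cS_{F_\infty}$, that is,
$$H(\Phi z)\le-F_\infty(\pr\Phi z)=-V(\pi\Phi z).$$
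This proves (\ref{subsol}).

The map $\Phi$ is symplectic, so $\Phi\gamma$ is a closed characteristic of $\cS_{F_\infty}$. Along $\Phi\gamma$, this hypersurface meets $\{H+V=0\}$ and is tangent to it. Therefore $\Phi\gamma$ is a reparametrized periodic orbit of $H+V$, of energy $0$, inside the graph of $dw$. Its action for $L-V$ is $\oint dw=0$. By (\ref{subsol}) we have $L-V\ge dw$, so every closed measure has nonnegative action. Thus this orbit carries a minimizing measure of $L-V$, and $\|V\|_{C^k}<\delta$. The first assertion is proved.

If (a) holds, apply this assertion to $L-V_0$ for each smooth $V_0$. It shows that $\cO^\infty(L)$ is dense in $C^\infty(M)$, and hence in $C^k(M)$. The sets $\cO^k(L)$ are open by (F4). So (a) implies (b). The converse is immediate.\qed

\medskip\noindent{\bf Proof of Theorem~\ref{thm1}.}
Combine Proposition~\ref{dense} with Theorem~\ref{thm2}.\qed

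\medskip\noindent{\bf Proof of the Corollary.}
By strict convexity, a minimizer $\nu$ is concentrated on the graph of a Borel vector field $v$. By (\ref{flux}), the vector measure $E=v\,\pi_\#\nu$ has divergence $\sum\lambda_i\delta_{x_i}$. Smirnov's decomposition [S] gives a Borel function $0\le f\le1$ such that $fE$ is divergence free and $(1-f)E$ is a superposition, without cancellation, of simple arcs from sources to sinks. Set $f=1$ where $v=0$. The measure $f\nu$ is closed; let $\beta$ be its mass. Replacing $f\nu$ by $\beta\nu_V$ preserves (\ref{flux}) and the total mass. Since $\nu_V$ is the only minimizing measure, this strictly lowers the action unless $f\nu=\beta\nu_V$.\qed

\section{Conclusion}
On a closed surface, the circulating part of a steady flow of least action lies on one hyperbolic periodic orbit, for an open and dense set of smooth potentials. This orbit plays the role that the maximum point of the potential plays in [W1].

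The assumption $d=2$ enters only in section~\ref{forms}, where disjoint orbits are ordered. We do not prove Ma\~n\'e's conjecture for $d\ge3$. By Theorem~\ref{thm2}, what remains there is exactly the density of $\cP$, for which any smooth perturbation of the Lagrangian may be used.

\begin{center}{\bf References}\end{center}
\begin{description}
\item{[B]} P. Bernard: {\it Existence of $C^{1,1}$ critical sub-solutions of the Hamilton--Jacobi equation on compact manifolds}, Ann. Sci. \'Ecole Norm. Sup. {\bf 40} (2007), 445--452.
\item{[BB]} P. Bernard and B. Buffoni: {\it Optimal mass transportation and Mather theory}, J. Eur. Math. Soc. {\bf 9} (2007), 85--121.
\item{[C]} G. Contreras: {\it Proof of the $C^2$ Ma\~n\'e's conjecture on surfaces}, arXiv:2408.01009.
\item{[CDS]} S. Conti, C. De Lellis and L. Sz\'ekelyhidi Jr.: {\it $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, Abel Symposia {\bf 7}, Springer, 2012, 83--116.
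\item{[CFR]} G. Contreras, A. Figalli and L. Rifford: {\it Generic hyperbolicity of Aubry sets on surfaces}, Invent. Math. {\bf 200} (2015), 201--261.
\item{[CI]} G. Contreras and R. Iturriaga: {\it Convex Hamiltonians without conjugate points}, Ergodic Theory Dynam. Systems {\bf 19} (1999), 901--952.
\item{[CM]} C. M. Carballo and J. A. G. Miranda: {\it Jets of closed orbits of Ma\~n\'e generic Hamiltonian flows}, arXiv:1106.3500.
\item{[CMP]} G. Contreras, L. Macarini and G. P. Paternain: {\it Periodic orbits for exact magnetic flows on surfaces}, Int. Math. Res. Not. (2004), 361--387.
\item{[E]} I. Ekeland: {\it On the variational principle}, J. Math. Anal. Appl. {\bf 47} (1974), 324--353.
\item{[F]} A. Fathi: {\it Weak KAM Theorem in Lagrangian Dynamics}, lecture notes.
\item{[FR]} A. Figalli and L. Rifford: {\it Closing Aubry sets I, II}, Comm. Pure Appl. Math. {\bf 68} (2015).
\item{[FS]} A. Fathi and A. Siconolfi: {\it Existence of $C^1$ critical subsolutions of the Hamilton--Jacobi equation}, Invent. Math. {\bf 155} (2004), 363--388.
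\item{[K]} A. K\"all\'en: {\it Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. {\bf 16} (1978), 29--50.
\item{[LL]} L. D. Landau and E. M. Lifshitz: {\it Mechanics}, 3rd ed., Pergamon, 1976.
\item{[Mn1]} R. Ma\~n\'e: {\it Generic properties and problems of minimizing measures of Lagrangian systems}, Nonlinearity {\bf 9} (1996), 273--310.
\item{[Mn2]} R. Ma\~n\'e: {\it Lagrangian flows: the dynamics of globally minimizing orbits}, Bol. Soc. Brasil. Mat. {\bf 28} (1997), 141--153.
\item{[Ms1]} D. Massart: {\it Two remarks about Ma\~n\'e's conjecture}, arXiv:0909.3378.
\item{[Ms2]} D. Massart: {\it Frequency locking for Tonelli Lagrangians}, arXiv:1104.4226.
\item{[Mt]} J. N. Mather: {\it Action minimizing invariant measures for positive definite Lagrangian systems}, Math. Z. {\bf 207} (1991), 169--207.
\item{[N]} J. Nash: {\it $C^1$ isometric imbeddings}, Ann. of Math. {\bf 60} (1954), 383--396.
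\item{[S]} S. K. Smirnov: {\it Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows}, St. Petersburg Math. J. {\bf 5} (1994), 841--867.
\item{[W1]} G. Wolansky: {\it Extended least action principle for steady flows under a prescribed flux}, arXiv preprint, July 2005.
\item{[W2]} G. Wolansky: {\it Limit theorems for optimal mass transportation}, arXiv:0903.0145.
\end{description}
\end{document}
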